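# Asymptotic completeness for quantum lattice systems on homogeneous trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness, at all energies and with no smallness assumption, for invariant finite range spin and fermion systems on a homogeneous tree with a stable product vacuum. The number of particles need not be conserved. The result covers the Heisenberg ferromagnet and the Hubbard model on the Bethe lattice, for any number of particles and any coupling.

## 1. The results

Let $\mathbb T$ be the tree in which every vertex has $q+1\ge3$ neighbours. Attach to each vertex a copy of a finite dimensional Hilbert space $\mathfrak s=\mathbb C\Omega_0\oplus\mathfrak s'$. The states with finitely many excited sites span the Hilbert space
$$\mathcal F=\bigoplus_{X\subset\mathbb T\ \text{finite}}\mathcal F_X,\qquad \mathcal F_X=\bigotimes_{x\in X}\mathfrak s',\qquad \mathcal F_\emptyset=\mathbb C\Omega .$$
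Functions of $X$, such as $N=|X|$ and $D=\operatorname{diam}X$, act by multiplication. To include fermions, we allow $\mathfrak s$ to be $\mathbb Z_2$-graded with $\Omega_0$ even; tensor products and flips are then graded. Given a local Hamiltonian $H$ on $\mathcal F$, asymptotic completeness is the assertion that every solution of $i\partial_tu=Hu$ eventually splits into freely moving particles, some of which may be composite.

We first recall what is known. For non relativistic $N$-body systems in $\mathbb R^d$ with short range forces, completeness is a theorem of Sigal and Soffer [19]; see also Graf [11]. These proofs rely on Galilean invariance, which gives every bound cluster a quadratic dispersion relation. On a lattice, the dispersion relation of a cluster is an unknown, possibly embedded, eigenvalue depending on the total momentum. This obstacle is discussed in [10, 8]; the three-body result of [5], for instance, is proved under additional spectral assumptions.

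For spin systems on $\mathbb Z^d$, scattering states were constructed by Hepp [15] for the Heisenberg ferromagnet, by Yarotsky [20] at weak coupling, and by Bachmann, Dybalski and Naaijkens [3] for gapped systems with an isolated mass shell. Completeness is known for two magnons [12], for the spin 1/2 chain through the Bethe ansatz [2], and for $N$-body systems too weakly coupled to bind [16]. We know of no published result for arbitrarily many particles in a non integrable lattice model at arbitrary coupling. The purpose of this paper is to prove one on trees. The proof uses the exponential growth of $\mathbb T$ and says nothing about $\mathbb Z^d$.

**Definition 1.1.** The Hamiltonian $H=\sum_{x\in\mathbb T}h_x$ is *admissible* if, for some $r\geq1$ and $\gamma>0$:

1. $h_x$ is even, self-adjoint, acts in the ball of radius $r$ around $x$, and $gh_xg^{-1}=h_{gx}$ for every automorphism $g$ of $\mathbb T$;
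2. $h_x\Omega=0$;
3. $H\ge\gamma N$.

By condition 2, $h_x$ vanishes unless $X$ meets its ball. Hence $\pm H\le CN$, and $H$ is self-adjoint with the same form domain as $N$. Condition 3 means that $\Omega$ remains a ground state when a small field is applied. It holds, for example, if an arbitrarily small multiple of $N$ is added to any nonnegative interaction satisfying conditions 1 and 2.

Set $U(t)=e^{-itH}$, and let $\mathcal F_{\rm pp}\ni\Omega$ be the closed span of the eigenvectors. In the spirit of Ruelle [18], we define the space of moving particles by
$$\mathfrak h=\Big\{\psi\perp\mathcal F_{\rm pp}\ :\ \lim_{R\to\infty}\sup_{t\in\mathbb R}\|1(D>R)U(t)\psi\|=0\Big\}.$$
A pair $(X,Y)$ is called *$T$-separated* if $X\neq\emptyset$, $\operatorname{diam}X\le T$ and $\operatorname{dist}(X,Y)>T$; we allow $Y=\emptyset$. Let $J_T:\mathcal F\otimes\mathcal F\to\mathcal F$ be the canonical map $\mathcal F_X\otimes\mathcal F_Y\to\mathcal F_{X\cup Y}$ on such pairs, and $0$ on the others. We put
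$$c_t(\psi)u=J_{\sqrt{|t|}}\big(U(t)\psi\otimes u\big).$$

**Theorem 1.2.** *Let $H$ be admissible.*

*(i) For $\psi_1,\dots,\psi_n\in\mathfrak h$ and every eigenvector $\chi$ of $H$, the limits*
$$\lim_{t\to\pm\infty}U(-t)\,c_t(\psi_1)\cdots c_t(\psi_n)\,U(t)\chi \tag{1.1}$$
*exist.*

*(ii) Let $\Gamma(\mathfrak h)$ be the graded symmetric Fock space, with vacuum $|0\rangle$. The maps sending $a^*(\psi_1)\cdots a^*(\psi_n)|0\rangle\otimes\chi$ to (1.1) extend to unitary operators*
$$W^\pm:\Gamma(\mathfrak h)\otimes\mathcal F_{\rm pp}\to\mathcal F,$$
*which intertwine $d\Gamma(H|_{\mathfrak h})\otimes1+1\otimes H$ with $H$.*

*(iii) $H$ has no singular continuous spectrum, and the set of its eigenvalues has countable closure.*

The factor $\mathcal F_{\rm pp}$ describes the excitations which stay at rest.

**Corollary 1.3.** *Let $H$ satisfy conditions 1 and 2 and commute with a charge $Q=\sum_xQ_x$, where $Q_x$ is a fixed even nonnegative operator on $\mathfrak s$ with kernel $\mathbb C\Omega_0$. Then (i) and (ii) hold, with $\chi$ a joint eigenvector of $H$ and $Q$, and (iii) holds in each eigenspace of $Q$. This applies to the Heisenberg and XXZ models of any spin over the fully polarized state, and to the Hubbard model with any coupling over the empty state.*

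Indeed, $H+cQ$ is admissible for large $c$. The group $e^{-itQ}$ has pure point spectrum, commutes with $D$ and is multiplicative under $J_T$. So adding $cQ$ changes neither $\mathcal F_{\rm pp}$, nor $\mathfrak h$, nor (1.1).

Here is an informal account of the proof. Fix an end of $\mathbb T$. A moving cluster spreads uniformly over the descendants of some vertex, and we let $\ell$ be its distance to that vertex. For large $\ell$ the motion is purely radial. Moreover, the probability of being near a given site is $O(q^{-\ell})$, *whatever the rest of the system does*. An outgoing cluster therefore never collides again.

The difficulty is to show that clusters do move, that is, that their dispersion relations are analytic with few critical values. We argue by induction on the energy, at a large scale $T$, with errors $O(e^{-cT})$. Suppose that the energy is not a threshold and that all incoming and outgoing clusters of lower energy are removed. Then what is left has diameter $O(T)$. Iterating this over a geometric sequence of scales gives a parametrix. It continues the resolvent meromorphically in both energy and momentum, which yields the dispersion relations at the next energy level.

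Several ingredients are borrowed. The splitting into incoming and outgoing states goes back to Lax–Phillips [17] and Enss [9]. Induction on the energy with an extended Hamiltonian is used by Dereziński–Gérard [7] for massive fields. The radial decomposition of a tree is as in [1]. A radial comparison dynamics on a narrow outgoing region, with a gain from volume growth, is used by Bouclet [4] for one particle on asymptotically hyperbolic manifolds. The role of analytic embedded mass shells is stressed in [8], where they are obtained by another method for two-body systems.

In Section 2, we give the definitions and derive Theorem 1.2 from statements proved later. Section 3 studies outgoing clusters. The parametrix is constructed in Section 4, and the induction is carried out in Section 5. Some standard weighted estimates are proved in the appendix.

## 2. The strategy of the proof of Theorem 1.2

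### 2.1 The setup

Fix an end $\omega$, with stabilizer $G_\omega$. Each vertex $x$ has one parent, towards $\omega$, and $q$ children. Its height $b(x)$ increases by one from parent to child. Let $\mathbb T_x$ consist of $x$ and its descendants, and let $G_x$ be the compact group of automorphisms equal to the identity outside $\mathbb T_x$.

The *root* of $X\ne\emptyset$ is the highest $x$ with $X\subset\mathbb T_x$. It lies in the convex hull of $X$. We also write $b$ for its height, which is an operator on $\mathcal F^+=\Omega^\perp$. For the Hausdorff distance between configurations, the root is 1-Lipschitz and $D$ is 2-Lipschitz. An operator has *range* $\rho$ if it only connects configurations at Hausdorff distance at most $\rho$. Thus $H$ has range $2r$.

The $G_x$-invariant vectors with root $x$ form a space which $G_\omega$ identifies canonically, for all $x$, with a single space $\mathcal E$. So $L^2(\mathbb T)\otimes\mathcal E\subset\mathcal F^+$. The operators $N$ and $D$ act on $\mathcal E$, where $1(D\le R)$ has finite rank. Let $S$ be the isometry
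$$S\delta_x=q^{-1/2}\sum_{y\text{ child of }x}\delta_y .$$
Define $\beta$ on $\mathcal F^+$ by letting $1(\beta\le j)$ project on the vectors fixed by all $G_x$ with $b(x)=j$. Then $\beta$ commutes with $b$ and with every operator commuting with $G_\omega$. We set
$$\ell=b-\beta,\qquad \mu=\max(D,\ell).$$
One has $\ell\ge-D$ and
$$\operatorname{Ran}1(\ell\ge L)=S^LL^2(\mathbb T)\otimes\mathcal E,\qquad L\ge0 .$$
Since $S^{*L}\to0$ strongly, $\ell$ is finite. The subspace $\{\ell\ge0\}$ is thereby identified with the half $\ell\geq0$ of
$$\mathcal F_\infty=L^2(\mathbb Z_\ell)\otimes\ker S^*\otimes\mathcal E,$$
and $S$ becomes the shift. We write $\langle N\rangle=N+1$.

**Lemma 2.1.** *On $\mathcal F^+\otimes\mathcal F$, for $L\geq0$,*
$$\big\|1(\operatorname{diam}X\le T,\ \operatorname{dist}(X,Y)\le R)\,\big(1(\ell\ge L)\otimes\langle N\rangle^{-1/2}\big)\big\|\le Cq^{(R+T-L)/2}.$$

*Proof.* For fixed $Y$, the condition confines the root of $X$ to a set $A$ with $|A|\le C|Y|q^{R+T}$. The squared Hilbert–Schmidt norm of $1_AS^L$ is $|A|q^{-L}$. ∎

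Let $\mathfrak A$ be the norm closure of the bounded finite range operators on $\mathcal F^+$ commuting with $G_\omega$. Let $A\in\mathfrak A$ have range $\rho$, and let $L\ge\rho$. Then $A(S^L\delta_x\otimes\phi)$ is $G_x$-invariant and has its roots in $\mathbb T_x$. It therefore equals
$$\sum_{|j|\le\rho}S^{L+j}\delta_x\otimes A_j\phi .$$
The $A_j$ do not depend on $x$, by invariance, nor on $L$, by summing over the children of $x$. So $A$ acts on $\{\ell\ge\rho\}$ as the convolution with symbol
$$\sigma_k(A)=\sum_je^{-ijk}A_j,\qquad k\in\mathbb R/2\pi\mathbb Z.$$
Each $\sigma_k$ is thus a contractive $*$-homomorphism, and extends to $\mathfrak A$.

Write $H=N^{1/2}H'N^{1/2}$ with $\gamma\le H'\in\mathfrak A$, and define
$$H(k)=N^{1/2}\sigma_k(H')N^{1/2}\quad\text{on }\mathcal E.$$
Since $(H-z)^{-1}=N^{-1/2}(H'-zN^{-1})^{-1}N^{-1/2}$, we have $f(H)\in\mathfrak A$ and $\sigma_k(f(H))=f(H(k))$ for continuous $f$ vanishing at infinity. Let $H_\infty$ be the operator on $\mathcal F_\infty$ with symbol $H(k)$, and $U_\infty(t)=e^{-itH_\infty}$. It agrees with $H$ on $\{\ell\ge2r\}$.

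**Lemma 2.2.** *Let $F=1(\mu\le R)$. The operators $FAF$, with $A$ bounded on $\mathcal F^+$ and commuting with $G_\omega$, form a finite dimensional algebra.*

*Proof.* We may take $R$ to be a nonnegative integer. As $G_\omega$ shifts $\beta$, the operator $FAF$ is determined by its restriction to $\operatorname{Ran}F\cap\{\beta=0\}$, where $|b|\le R$. This space is the sum, over $b(x)=-R-1$, of its finite dimensional parts $\mathcal V_x$ supported in $\mathbb T_x$. The group $G_x$ has no nonzero fixed vector in $\mathcal V_x$, and it fixes $\mathcal V_{x'}$ pointwise for $x'\ne x$. Averaging over $G_x$ shows that $FAF$ is block diagonal. Finally, $G_\omega$ conjugates the blocks to one another. ∎

### 2.2 Negligible operators

From now on $T$ is a large integer parameter, usually omitted from the notation, and $J=J_T$. We consider families $V=V_T$ of operators between the spaces $\mathbb C$, $\mathcal F$, $\mathcal F_\infty$ and their tensor products, $N$ being the total number.

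The family $V$ is *tempered* if for each $s$ there is $s'$ such that $\|\langle N\rangle^sV\langle N\rangle^{-s'}\|=O(T^{s'})$, and likewise for $V^*$. For tempered $V$ we write $V\approx0$ if
$$\|V\langle N\rangle^{-s}\|=O(e^{-cT})\quad\text{for some }s\text{ and some }c>0.$$
By the Cauchy–Schwarz inequality, this property is stable under adjoints, and under products and tensor products with tempered families.

If $V\approx0$ and every $\|\langle N\rangle^sV\|$ is polynomially bounded, then $\|V\|=O(e^{-cT})$. Below, this applies whenever the factors of $V$ are bounded and one of them cuts off high energies. We use it without further mention.

The *$T$-components* of $X$ are the classes of points joined by chains with steps at most $T$. The operator $J^*$ extracts, in all possible ways, a $T$-component of diameter at most $T$. So $JJ^*$ is at most the number of components, and $J$ is tempered. If $1_{\rm sep}$ is the indicator of the $T$-separated pairs, then
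$$J^*J=\big[1+(1\otimes J)(\mathrm{flip}\otimes1)(1\otimes J^*)\big]1_{\rm sep},\tag{2.1}$$
because the extracted component is either the inserted one or a component of the rest.

A *window* is a finite union of compact intervals of $(0,\infty)$. We write $I\Subset I'$ if $I$ lies in the interior of $I'$, and we set
$$g_I(\lambda)=\sqrt{T/\pi}\int_Ie^{-T(\lambda-\lambda')^2}d\lambda' .$$
Away from $\partial I$, this function is exponentially close to $1_I$. Moreover,
$$|g_I(\lambda+iy)|\le e^{Ty^2}g_I(\lambda),\qquad g_I(H)\approx\int_{|s|\le T}\hat g_I(s)U(s)\,ds,\quad |\hat g_I|\le C.\tag{2.2}$$

Let $H^{(2)}=H\otimes1+1\otimes H$. The distance between two pairs of configurations is the sum of the Hausdorff distances. Let $\mathcal C$ be the boundary of the sector $|\operatorname{Im}z|\le(\operatorname{Re}z+1)/2$. For $f$ entire with Gaussian decay in this sector, put $|f|=\int_{\mathcal C}|f(z)||dz|$. If $f=e^{-it\lambda}g_I$ and $t=O(T)$, then $|f|\le e^{CT}$.

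**Lemma 2.3.** *There is $\varepsilon_0>0$ such that the following hold.*

*(a) For integers $s\geq0$, the operators $H^s$ and $N^s$ have equivalent graph norms. So do $H(k)^s$ and $N^s$, uniformly in $k$.*

*(b) For each $E$ there is $n_0$ such that $e^{\varepsilon_0\operatorname{rad}}1(H\le E)$ is bounded. Here $\operatorname{rad}(X)$ is the least radius for which $n_0$ balls cover $X$.*

*(c) If $\varphi$ is real and $\varepsilon_0$-Lipschitz, then $\|e^\varphi f(H)e^{-\varphi}\|\le C|f|$. The same holds for $H^{(2)}$.*

*(d) Let $H_1\in\{H,H^{(2)}\}$ and $H_2\in\{H,H_\infty\}$. Let $\mathcal J$ be bounded and preserve $N$. If $H_2\mathcal J-\mathcal JH_1$ vanishes on $\{\varphi>0\}$, with $\varphi$ 1-Lipschitz, then*
$$\|(f(H_2)\mathcal J-\mathcal Jf(H_1))1(\varphi\ge R)\|\le C\|\mathcal J\|\,|f|\,e^{-\varepsilon_0R}.$$

*Proof.* See the appendix. ∎

By working on each eigenspace of $\beta$, we may also use Lipschitz functions of $(D,\ell)$ as weights for $H$ in (c) and (d).

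### 2.3 Outgoing and incoming clusters

Let $P_\lambda(k)=1_{\{\lambda\}}(H(k))$.

**Definition 2.4.** An energy $\lambda_0>0$ is *regular* if the following holds near $(k_0,\lambda_0)$, for every real $k_0$. The set $\{(k,\lambda):P_\lambda(k)\ne0\}$ is either empty, or it is the graph of a real analytic function $\lambda(k)$ with $\lambda'\ne0$, and $e^{\varepsilon D}P_{\lambda(k)}(k)e^{\varepsilon D}$ is analytic for some $\varepsilon>0$. We denote by $\mathcal O$ the open set of regular energies.

Over each interval of $\mathcal O$, the eigenvalues form finitely many analytic arcs $k=k_\nu(\lambda)$, which we call *bands*. Let $\mathcal B^\pm\subset\mathcal F_\infty$ be the closed span of the bands over $\mathcal O$ with $\pm\lambda'>0$. For each window $K\subset\mathcal O$, fix $\chi_K\in C_0^\infty(\mathcal O;[0,1])$ equal to 1 near $K$. Let $\Pi_K^\pm$ be the operator on $\mathcal F_\infty$ with symbol
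$$\Pi_K^\pm(k)=\sum_{\text{bands with }\pm\lambda'>0}(\chi_Kg_K)(\lambda(k))\,P_{\lambda(k)}(k).$$
We obtain $\pi_K^\pm$ from $\Pi_K^\pm$ by truncating the convolution kernel to $|j|\le T$ and multiplying by $1(D\le T)$ on both sides.

**Definition 2.5.** A *class* is a pair $\alpha=(K,L)$, where $K\subset\mathcal O$ is a window and $L\ge5$ is an integer. We write $\alpha\prec\alpha'$ if $K\Subset K'$ and $L\ge L'+2$. We set
$$B_\alpha^\pm=\pi_K^\pm\,1(\ell\ge LT)\,\pi_K^\pm,\qquad A_\alpha^\pm=(B_\alpha^\pm\otimes1)J^* .$$

The operator $B_\alpha^\pm$ lives in $\{\ell\ge4T\}$, so it acts on $\mathcal F$. It is self-adjoint, commutes with $G_\omega$ and has range $O(T)$. The operator $A_\alpha^+$ detects an outgoing cluster, and $A_\alpha^-$ an incoming one. For $t\ge0$ put
$$B_\alpha^\pm(t)=1(\ell\ge0)\,U_\infty(\pm t)\,\Pi_K^\pm\,1(\ell\ge LT)\,\pi_K^\pm .$$

**Proposition 2.6.** *(a) There is $v>0$, depending only on $K$, such that, for $\alpha\prec\alpha'$ and uniformly in $t\ge0$,*
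$$U(\pm t)(A_\alpha^\pm)^*\approx J_{T+\sqrt t}\big(B_\alpha^\pm(t)\otimes U(\pm t)\big),\tag{2.3}$$
$$B_\alpha^\pm(t)\approx1(D\le T,\ \ell\ge4T+vt)B_\alpha^\pm(t)\approx B_{\alpha'}^\pm B_\alpha^\pm(t).\tag{2.4}$$
*For $t=O(T)$, one may replace $J_{T+\sqrt t}$ by $J$.*

*(b) The strong limits*
$$W_0^\pm=\lim_{t\to\pm\infty}U(-t)1(\ell\ge0)U_\infty(t),\qquad W_1^\pm=\lim_{t\to\pm\infty}U(-t)J_{\sqrt{|t|}+O(1)}\big(1(\ell\ge0)U_\infty(t)\otimes U(t)\big)$$
*exist on $\mathcal B^\pm$ and on $\mathcal B^\pm\otimes\operatorname{Dom}N$ respectively. They are bounded and intertwine the dynamics. $W_0^\pm$ is isometric, and $W_1^\pm$ does not depend on the $O(1)$. For $\psi\in\operatorname{Ran}W_0^\pm$,*
$$\lim_{R\to\infty}\sup_{\pm t\ge0}\|1(D>R)U(t)\psi\|=0,\qquad \lim_{t\to\pm\infty}\big\|(1-1_{\rm sep})(U(t)\psi\otimes\langle N\rangle^{-1/2})\big\|=0,\tag{2.5}$$
*where $1_{\rm sep}$ is taken at scale $\sqrt{|t|}$.*

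The next operators remove the outgoing or incoming clusters. Their construction depends on an upper bound for the energy, which is fixed in each application.

**Proposition 2.7.** *Fix $E_{\max}$. For each class $\alpha$ there are self-adjoint, uniformly bounded, tempered operators $\Phi_\alpha^\pm$ of range $O(T)$, commuting with $G_\omega$. For $\alpha\prec\alpha'$ and windows $I\subset(0,E_{\max})$, they have the following properties.*

*(a) $A_\alpha^\pm\Phi_{\alpha'}^\pm\approx0$.*

*(b) $(1-\Phi_\alpha^\pm)g_I(H)\approx(A_\alpha^\pm)^*V$ for some tempered $V$.*

*(c) If $V$ is tempered and $A_{\alpha'}^\pm V\approx0$, then, uniformly for $T\le t=O(T)$,*
$$V^*(1-\Phi_\alpha^\pm)g_I(H)\approx0,\qquad V^*U(\pm t)g_I(H)(1-\Phi_\alpha^\pm)\approx0 .$$

*(d) Let $m=\mu$, or let $m=D$ and $I\cap K=\emptyset$. Then, uniformly for $t\ge2T$,*
$$1(m\le vt/2)\,U(\pm t)g_I(H)(1-\Phi_\alpha^\pm)\approx0.$$

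Both propositions are proved in Section 3.

### 2.4 The main steps

**Definition 2.8.** A window $I$ is *cleared* by a window $K\subset\mathcal O$ if, for every $L\ge5$, there is $M$ such that
$$V'^*U(t)g_I(H)V\approx0\quad\text{uniformly for }MT\le t=O(T),$$
whenever $V,V'$ are tempered, $A^-_{(K,L)}V\approx0$ and $A^+_{(K,L)}V'\approx0$.

In words, a state with energy in $I$ and no incoming cluster must produce an outgoing one.

**Theorem 2.9.** *For each $E\in\{\gamma,2\gamma,\dots\}$ there is a closed countable set $\Sigma\subset\{0\}\cup[\gamma,E]$ with the following properties. It contains $0$, $E$ and the eigenvalues of $H$ in $[0,E]$. One has $(0,E)\setminus\Sigma\subset\mathcal O$. Every window in $(0,E)\setminus\Sigma$ is cleared by a window in $\mathcal O\cap(0,E)$.*

*Proof.* See Section 5. ∎

**Proof of Theorem 1.2.** Let $\mathfrak h^\pm=\operatorname{Ran}W_0^\pm$. These spaces reduce $H$, which is absolutely continuous on them since $\lambda'\ne0$. We first prove the theorem for $t\to+\infty$ with $\mathfrak h^+$ in place of $\mathfrak h$. The case $t\to-\infty$ is symmetric.

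*Step 1: existence.* If $\psi=W_0^+f$ and $u\in\operatorname{Dom}N$, then
$$U(-t)c_t(\psi)U(t)u\to c(\psi)u:=W_1^+(f\otimes u).$$
If $\psi$ has bounded energy, $c_t(\psi)$ maps $\operatorname{Dom}N^{s+1}$ to $\operatorname{Dom}N^s$ uniformly in $t$. By interpolation, the convergence then holds in every $\operatorname{Dom}N^s$ for $u$ in their intersection. Hence (1.1) exists and equals $c(\psi_1)\cdots c(\psi_n)\chi$.

Each $c_t$ adds exactly one component, so
$$\|c_t(\psi_1)\cdots c_t(\psi_n)u\|\le\|\psi_1\|\cdots\|\psi_n\|\,\|(N+n)^{n/2}u\|.$$
This removes the restriction on the energy.

*Step 2: isometry.* By (2.1) and (2.5), for $\psi,\psi'$ of definite parity, the graded commutator of $c_t(\psi')^*$ and $c_t(\psi)$ tends to $\langle\psi',\psi\rangle$. The convergence is in norm, as operators from $\operatorname{Dom}N^2$ to $\mathcal F$.

Also $c_t(\psi)^*\chi\to0$ for fixed $\chi\in\operatorname{Dom}N$. By density it suffices to check this for $\chi$ supported on finitely many configurations. For large $t$ the vector is then $\langle U(t)\psi,\chi\rangle\Omega$, which tends to $0$.

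The scalar products of the vectors (1.1) are therefore those of Fock space. Thus $W^+$ is an intertwining isometry. Let $\mathcal R$ be its range.

*Step 3: completeness.* We show that $1(H<E)\mathcal F\subset\mathcal R$ for $E=\gamma,2\gamma,\dots$ This is clear for $E=\gamma$. Assume it for $E$.

Since $H_\infty\ge\gamma$,
$$1(H<E+\gamma)c(\psi)u=1(H<E+\gamma)c(\psi)1(H<E)u .$$
The vectors (1.1) with $\psi_i$ of bounded energy span an invariant dense subspace of $\mathcal R$. It is a core for $H|_{\mathcal R}$, and $c(\psi)$ maps it into $\mathcal R$. It follows that
$$1(H<E+\gamma)\operatorname{Ran}W_1^+\subset\mathcal R.\tag{2.6}$$

Let $\Sigma$ be given by Theorem 2.9 for $E+\gamma$. Take a window $I\subset(0,E+\gamma)\setminus\Sigma$ and a vector $u\in\mathcal F^+$ supported on finitely many configurations. For large $T$ we have $J^*u=u\otimes\Omega$ and $\|1(\ell\ge T)u\|=O(q^{-T/2})$. So $A_\alpha^-u\approx0$ for all $\alpha$.

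By Theorem 2.9 and Proposition 2.7(a), there are $\alpha$ and $M$ with $\Phi_\alpha^+U(MT)g_I(H)u\approx0$. By Proposition 2.7(b),
$$U(MT)g_I(H)u\approx(A_\alpha^+)^*w$$
with $w$ tempered. Letting $t\to\infty$ in (2.3) shows that this vector is exponentially close to $\operatorname{Ran}W_1^+$. By (2.6), the distance from $g_I(H)u$ to $\mathcal R$ tends to zero. Hence $1_I(H)u\in\mathcal R$. Since $\Sigma$ is countable, $1_\Sigma(H)\mathcal F\subset\mathcal F_{\rm pp}\subset\mathcal R$, and the induction is complete.

So $W^+$ is unitary. Together with Theorem 2.9, this gives (iii).

*Step 4: $\mathfrak h^+=\mathfrak h^-=\mathfrak h$.* The orthogonal complement of $\mathcal F_{\rm pp}\oplus\mathfrak h^+$ is spanned by vectors (1.1) with at least two nonempty parts. Hence
$$1(D\le R)U(t)u\to0\quad(t\to+\infty)\qquad\text{for }u\perp\mathcal F_{\rm pp}\oplus\mathfrak h^+.\tag{2.7}$$

We now use the mass transport principle [14]. Fix a vertex $x_0$. For a bounded operator $A$ on $\mathcal F^+$ commuting with all automorphisms, set
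$$\|A\|_2^2=\sum_{X\ni x_0}|X|^{-1}\|A1_X\|_{HS}^2=\sum_yf(x_0,y),\qquad f(x,y)=\sum_{X\ni x,\,Y\ni y}\frac{\|1_YA1_X\|_{HS}^2}{|X||Y|}.$$
The function $f$ is invariant under automorphisms, hence symmetric. So $\|A^*\|_2=\|A\|_2$, and conjugation by $U(1)$ preserves $\|\cdot\|_2$.

Now $\|1(D\le R)\|_2<\infty$. By von Neumann's ergodic theorem, the difference between the averages of $U(-t)1(D\le R)U(t)$ over the integers $1\le t\le n$ and $-n\le t\le-1$ tends to zero in $\|\cdot\|_2$. Being bounded and invariant, it also tends to zero strongly.

Apply this to $\psi\in\mathfrak h^-$ and let $R\to\infty$. By (2.5) and (2.7), the projection of $\psi$ on $\mathcal F_{\rm pp}\oplus\mathfrak h^+$ has norm $\|\psi\|$. So $\mathfrak h^-\subset\mathfrak h^+$, with equality by symmetry. Then (2.5) gives $\mathfrak h^+\subset\mathfrak h$, and (2.7) gives the converse. ∎

## 3. Propagation of outgoing clusters

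We treat the sign $+$ and drop it from the notation.

**Lemma 3.1.** *Let $\kappa_t(j)$ be the convolution kernel of $U_\infty(t)\Pi_K$. There are $v,c>0$ such that, for all $n$ and all $t\ge0$,*
$$\|\kappa_t(j)\|\le C_ne^{-cT}(T+t+|j|)^{-n}\qquad\text{if }j\le vt-T .$$
*For $t=0$ this holds for all $|j|\ge T$.*

*Proof.* The kernel is a finite sum of integrals
$$\frac1{2\pi}\int e^{i(jk_\nu(\lambda)-t\lambda)}(\chi_Kg_K)(\lambda)\,P_\lambda(k_\nu(\lambda))\,k_\nu'(\lambda)\,d\lambda .$$
Choose $v$ with $0<k_\nu'\le1/(2v)$ on $\operatorname{supp}\chi_K$. If $j\le vt-T$, then
$$jk_\nu'-t\le-c(T+t+|j|).$$
Each derivative of $g_K$ costs a factor $T^{1/2}$, so integration by parts gives the bound without the factor $e^{-cT}$.

Next deform $\lambda$ to $\lambda-i\delta\chi_1(\lambda)$. Here $0\le\chi_1\le1$ is smooth, equals 1 near $K$, and is supported where $\chi_K=1$. For small $\delta$, (2.2) bounds the integrand by $Ce^{-c\delta\chi_1T}g_K(\lambda)$, which is $O(e^{-c'T})$. The geometric mean of the two bounds gives the claim.

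For $t=0$ and $j\ge T$, deform in the other direction. ∎

Since the bands decay exponentially in $D$, it follows that $\|\pi_K-\Pi_K\|=O(e^{-cT})$. By Lemma 2.3(a), the operators $N^s\pi_K$ are polynomially bounded and the $N^s\Pi_K$ are bounded.

**Proof of Proposition 2.6.** By Lemma 3.1, the part of $U_\infty(t)\Pi_K1(\ell\ge LT)$ in $\{\ell<(L-1)T+vt\}$ is $O(e^{-cT}(1+t)^{-4})$. Also $\Pi_{K'}\Pi_K\approx\Pi_K$ if $K\Subset K'$. This proves (2.4).

Let $T_t=T+\sqrt t$, and let $\mathcal U_t$ be the set of pairs with
$$X\ne\emptyset,\qquad \operatorname{diam}X\le T_t/2,\qquad \operatorname{dist}(X,Y)\ge2T_t .$$
Put $w(t)=(B_\alpha(t)\otimes U(t))w$. We combine the estimate above, the decay of the bands in $D$, and Lemma 2.1 with $\ell\ge4T+vt$. They show that the part of $w(t)$ outside $\mathcal U_t$ has norm
$$O(e^{-cT}(1+t)^{-4})\|\langle N\rangle w\|.$$
The moments of $N$ in $w(t)$ are bounded uniformly in $t$. By the Cauchy–Schwarz inequality, both bounds therefore persist after multiplication by $N^2$, with $(1+t)^{-2}$, a smaller $c$ and a higher moment of $w$.

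On $\mathcal U_t$, all the $J_{T'}$ with $|T'-T_t|\le1$ coincide and intertwine $H^{(2)}$ with $H$. Moreover $H=H_\infty$ on $\{\ell\ge2r\}$. Duhamel's formula gives, for $0\le t'\le1$,
$$\big\|U(t')J_{T_t}w(t)-J_{T_{t+t'}}w(t+t')\big\|\le Ce^{-cT}(1+t)^{-2}\|\langle N\rangle^sw\| .$$
Summing over unit intervals proves (2.3). If $t\le T^2$, then $J_T=J_{T_t}$ on $\mathcal U_t$.

For (b), fix $T$ and take $f=\Pi_Kf_0$, with $f_0$ finitely supported in $\ell$. Such vectors span a dense subspace of $\mathcal B^+$. For large $t$, the same computation gives summable errors, and it allows any bounded change of $T_t$. It proves the existence of both limits and (2.5), for such $f$ and for a second factor in all $\operatorname{Dom}N^s$. The general case follows from the bound $\|J_{T'}w\|\le\|(1\otimes\langle N\rangle^{1/2})w\|$. Finally, $W_0^+$ is isometric because $U_\infty(t)f$ leaves $\{\ell<0\}$. ∎

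**Proof of Proposition 2.7.** Take $n_0$ from Lemma 2.3(b) for $E_{\max}$. Let $p$ be the projection on configurations with at most $n_0$ $T$-components. This condition holds when $\operatorname{rad}\le T/2$, so
$$(1-p)g_I(H)\approx0 .\tag{3.1}$$
With $B=B_\alpha$, define
$$\Gamma_0=1,\qquad\Gamma_n=J(B\otimes\Gamma_{n-1})J^*,\qquad\Phi_\alpha=\sum_{n=0}^{n_0}\frac{(-1)^n}{n!}\Gamma_n\,p .\tag{3.2}$$
The operator $\Gamma_n$ extracts $n$ components, applies $B$ to each and reinserts them. It preserves the number of components, and vanishes when there are fewer than $n$. So $\Phi_\alpha$ is self-adjoint, uniformly bounded, tempered and of range $O(T)$. Moreover,
$$1-\Phi_\alpha=1-p+A_\alpha^*V\quad\text{with }V\text{ tempered}.\tag{3.3}$$
Together with (3.1), this proves (b).

By Lemma 2.1, $1_{\rm sep}(B\otimes1)\approx B\otimes1$. Also, $(1\otimes J^*)J^*$ is unchanged by the flip of the first two factors. Hence (2.1) gives, by induction on $n$,
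$$J^*\Gamma_n\approx\big(nB\otimes\Gamma_{n-1}+1\otimes\Gamma_n\big)J^* .$$
Since $(1\otimes\Gamma_{n_0})J^*p=0$, we obtain
$$J^*\Phi_\alpha\approx\Big((1-B_\alpha)\otimes\sum_{n<n_0}\frac{(-1)^n}{n!}\Gamma_n\Big)J^*p .$$
By the adjoint of (2.4) at $t=0$, we have $B_\alpha(1-B_{\alpha'})\approx0$. This proves (a).

It also gives $A_\alpha\approx(B_\alpha\otimes1)A_{\alpha'}$, and hence the first part of (c). For $0\le t=O(T)$, (2.3) and (2.4) give
$$U(t)A_\alpha^*\approx A_{\alpha'}^*\big(B_\alpha(t)\otimes U(t)\big).$$
With (2.2), (3.1) and (3.3), this yields the second part of (c).

For (d), it suffices to consider $U(t)g_I(H)A_\alpha^*$. We write it using (2.2) and (2.3); all the times involved are at least $t/2$. There are two contributions.

- If the second factor is orthogonal to $\Omega$, then (2.4) and Lemma 2.1 force $D\ge\operatorname{dist}(X,Y)>vt/2$.
- If the second factor is $\Omega$, then (2.4) forces $\ell>vt/2$. When $I\cap K=\emptyset$, this whole contribution is negligible, since $g_Ig_K=O(e^{-cT})$. ∎

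## 4. A parametrix for the resolvent

In this section we work on $\mathcal F^+$.

**Definition 4.1.** Let $m$, $I$, $\alpha$ be as in Proposition 2.7(d). The triple $(m,I,\alpha)$ is *confining* if there are $M_0\ge1$ and $\Lambda\geq1$ such that, with $t_0=M_0T$ and $F=1(m\le\Lambda T)$,
$$Z:=\Phi_\alpha^+U(t_0)g_I(H)\Phi_\alpha^-\approx FZF .$$

### 4.1 Meromorphic continuation

**Proposition 4.2.** *Let $(m,I,\alpha)$ be confining, and let $E_0$ be interior to $I$.*

*(a) If $m=\mu$, then $e^{-\mu}(H-z)^{-1}e^{-\mu}$ extends meromorphically from $\operatorname{Im}z>0$ to a neighbourhood of $E_0$.*

*(b) If $m=D$, then $e^{-D}(H(k)-z)^{-1}e^{-D}$ extends from $\operatorname{Im}z>0$ as a quotient $A(k,z)/d(k,z)$. The operator $A$ and the scalar $d$ are holomorphic in a complex neighbourhood of $\mathbb R\times\{E_0\}$, and $d(k,\cdot)\not\equiv0$ for real $k$.*

*Proof.* *Step 1: a damped group.* For $t>0$, set
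$$\Theta(t)=e^{-it(H-E_0)-t(H-E_0)^2}=(4\pi t)^{-1/2}\int e^{-(s-t)^2/4t}e^{isE_0}U(s)\,ds .$$
For $t\ge T$ we have $\Theta(t)\approx\Theta(t)g_I(H)$, and the integral may be restricted to $|s-t|\le t/4$. Proposition 2.7(d) and its adjoint give, uniformly for $t\ge4t_0$,
$$1(m\le vt/4)\,\Theta(t)(1-\Phi^+)\approx0,\qquad(1-\Phi^-)U(-t_0)\Theta(t)\,1(m\le vt/4)\approx0 .\tag{4.1}$$
The second relation implies
$$\Phi^+\Theta(t)1(m\le vt/4)\approx ZU(-t_0)\Theta(t)1(m\le vt/4).\tag{4.2}$$

By Lemma 2.3(c), for $\varepsilon_0$-Lipschitz $\varphi$,
$$\|e^\varphi\Theta(t)e^{-\varphi}\|\le C(1+t^{-1/2})e^{Ct}.\tag{4.3}$$
So there is $C_1$ such that, for $t\ge1$, $\Theta(t)$ maps $\{m\le R\}$ into $\{m\le R+C_1t\}$ up to an error $O(e^{-t})$. Also, $\Phi^+$ changes $m$ by at most $C_2T$.

*Step 2: the scales.* Choose an integer $\nu\ge2+4(C_1+1)/v$. Then choose $M\ge\max(4M_0,C_2)$ with $vM/4\ge\nu(2\Lambda+C_2)$. With $T_0$ a large integer, put, for $l\ge0$,
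$$T_l=\nu^lT_0,\qquad s_l=MT_l,\qquad\rho_l=vs_l/4,\qquad F_l=1(m\le\rho_l).$$
Let $\Phi_l$ be $\Phi^+$ at scale $T_l$, and define
$$O_l=F_{l+1}(1-\Phi_l)\Theta(s_l)F_l,\qquad Q_l=\Theta(s_l)F_l-O_l .$$
We claim that, with errors $O(e^{-cT_l})$ in norm and uniformly in $t\ge0$,
$$Q_l\approx1(m\le\Lambda T_l)Q_l,\qquad Q_{l+1}O_l\approx0,\qquad F_{l+1}\Theta(t)O_{l+1}O_l\approx0 .\tag{4.4}$$

Since $\rho_{l+1}\ge\rho_l+C_1s_l+C_2T_l$, the factor $F_{l+1}$ in $O_l$ can be dropped. Hence $Q_l\approx\Phi_l\Theta(s_l)F_l$, and (4.2) gives the first relation.

Next, since $(\Lambda+C_2)T_{l+1}\le\rho_{l+1}$,
$$Q_{l+1}O_l\approx1(m\le\Lambda T_{l+1})\,\Phi_{l+1}F_{l+1}\Theta(s_{l+1})O_l .$$
This is negligible by the first relation of (4.1).

Finally, $\Theta(t)O_{l+1}O_l\approx\Theta(t+s_{l+1})O_l$, and (4.1) applies again. This proves (4.4).

*Step 3: summation.* For $\operatorname{Re}\zeta>0$, let
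$$G(\zeta)=\int_0^\infty e^{-\zeta t}\Theta(t)\,dt,\qquad G_l(\zeta)=\int_0^{s_l}e^{-\zeta t}\Theta(t)\,dt .$$
Then $GF_l=G_lF_l+e^{-\zeta s_l}G(Q_l+O_l)$. Set $F_{-1}=0$ and, for $l\ge j\ge0$,
$$O_{lj}=e^{-\zeta(s_j+\dots+s_{l-1})}\,O_{l-1}\cdots O_j\,(F_j-F_{j-1}).$$
Iterating the identity for $GF_l$ gives
$$e^{-\varepsilon m}G(\zeta)e^{-\varepsilon m}\big(1-\mathcal Q(\zeta)\big)=\mathcal G(\zeta),\tag{4.5}$$
where
$$\mathcal Q=\sum_{l\ge j}e^{-\zeta s_l}e^{\varepsilon m}Q_lO_{lj}e^{-\varepsilon m},\qquad\mathcal G=\sum_{l\ge j}e^{-\varepsilon m}G_lO_{lj}e^{-\varepsilon m}.$$

We claim that, for $\varepsilon$ small and then $\delta$ small, each term of these sums is $O(e^{-cT_l})$ on $\operatorname{Re}\zeta\ge-\delta$. Products of the $O_i$ cost at most $C^l$, and the exponentials in $\zeta$ cost at most $e^{2\delta s_l}$. By (4.3), $\|e^{\varepsilon_0m/2}Q_l\|\le e^{CT_l}$. By interpolation, the first two errors in (4.4) thus remain exponentially small after multiplication by $e^{\varepsilon m}$. The gain comes from the following sources.

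- In $\mathcal Q$ with $l=j\ge1$: the first relation of (4.4), together with $\rho_{j-1}\ge2\Lambda T_j$.
- In $\mathcal Q$ with $l>j$: the second relation of (4.4).
- In $\mathcal G$ with $l\le j+1$ and $j\geq1$: the right weight, which is at most $e^{-\varepsilon\rho_{j-1}}$.
- In $\mathcal G$ with $l\ge j+2$: the left weight and the third relation of (4.4).

Only finitely many terms remain, so the claim holds. Thus $\mathcal Q$ and $\mathcal G$ are holomorphic on $\operatorname{Re}\zeta>-\delta$. Moreover, $\mathcal Q\to0$ as $\operatorname{Re}\zeta\to\infty$, and $\|\mathcal Q(1-F_j)\|\le1/2$ for some fixed $j$.

*Step 4: inversion.* Put $\mathcal Q'=(1-\mathcal Q(1-F_j))^{-1}\mathcal Q$. Then
$$1-\mathcal Q=\big(1-\mathcal Q(1-F_j)\big)(1-\mathcal Q'F_j).$$
Inverting $1-\mathcal Q$ therefore amounts to inverting $F_j-F_j\mathcal Q'F_j$ on $\operatorname{Ran}F_j$.

If $m=\mu$, this takes place in the finite dimensional algebra of Lemma 2.2. The inverse is meromorphic by Cramer's rule.

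If $m=D$, every term lies in $\mathfrak A$. By (4.3) and the finite range of $\Phi_l$, the conjugate of a term by $e^{\pm\varepsilon_0b/2}$ has norm at most $e^{CT_l}$. The part of the term which changes $b$ by $i$ thus has norm at most
$$C\min\big(e^{-cT_l},e^{CT_l-\varepsilon_0|i|/2}\big)\le Ce^{-c'(T_l+|i|)}.$$
So the series for $\sigma_k(\mathcal Q)$ and $\sigma_k(\mathcal G)$ converge uniformly in a strip $|\operatorname{Im}k|<\delta'$, where they are holomorphic. Now $F_j$ has finite rank on $\mathcal E$, so Cramer's rule applies again, after increasing $j$. The determinant tends to 1 as $\operatorname{Re}\zeta\to\infty$.

To conclude, take $\zeta=-i(z-E_0)-(z-E_0)^2$ and $z'=2E_0-z-i$. Then
$$(H-z)^{-1}=(z-z')G(\zeta)+(H-z')^{-1},$$
and the last term is holomorphic near $z=E_0$. By (A.1), its symbol is also holomorphic in a strip. Both assertions follow from (4.5). ∎

### 4.2 Two reductions

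**Lemma 4.3.** *Let $(m,I',\alpha)$ be confining, with operator $Z$. Let $I\Subset I'$ and $\alpha\prec\alpha'$. There is $M$ such that, for tempered $V,V'$ with $A^-_{\alpha'}V\approx0$ and $A^+_{\alpha'}V'\approx0$,*
$$V'^*U(t)g_I(H)V\approx V'^*Z\,U(t-2t_0)g_I(H)\,ZV,\qquad MT\le t=O(T).$$

*Proof.* Since $g_I\approx g_Ig_{I'}$, Proposition 2.7(c) gives
$$V'^*U(t)g_I(H)V\approx V'^*U(t-t_0)g_I(H)\,ZV\approx V'^*\Phi_\alpha^+U(t_0)g_{I'}(H)\,U(t-2t_0)g_I(H)\,ZV.$$
Now $Z\approx FZ$. For $M$ large, the adjoint of Proposition 2.7(d) allows us to insert $\Phi_\alpha^-$ in front of $U(t-2t_0)g_I(H)F$. ∎

**Lemma 4.4.** *Let $\tilde H$ be $H$ or $H(k)$, let $P_c$ be its continuous spectral projection, and let $I\Subset I''$. Assume that, on $I''$, the measure $e^{-m}1_{d\lambda}(\tilde H)P_ce^{-m}$ has a density which is holomorphic and bounded in a complex neighbourhood of $I''$, uniformly in $k$. Then for each $\Lambda$ there is $M$ such that, with $F=1(m\le\Lambda T)$,*
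$$\|Fe^{-it\tilde H}g_I(\tilde H)P_cF\|=O(e^{-cT}),\qquad t\ge MT.$$

*Proof.* Take $I\Subset I'\Subset I''$. For any fixed $n$, we may replace $g_I$ by $1_{I''}g_Ig_{I'}^n$. Replacing the two factors $F$ by $e^{-m}$ then costs $e^{2\Lambda T}$.

Push each interval of $I''$ down to $\operatorname{Im}\lambda=-\delta$, keeping its endpoints. For small $\delta$, (2.2) gives $|g_I|,|g_{I'}|=O(e^{-c_1T})$ on the vertical sides. On the horizontal side, the integrand is $O(e^{(n+1)\delta^2T-\delta t})$. Choose $n$ with $nc_1>2\Lambda$, and then $M$ large. ∎

## 5. The induction on the energy

We now prove Theorem 2.9. For $E=\gamma$ take $\Sigma=\{0,\gamma\}$: neither $H$ nor $H(k)$ has spectrum in $(0,\gamma)$.

Assume the theorem for $E$, with the set $\Sigma$, and fix $E_{\max}=E+\gamma$. The set of thresholds
$$\tau=\{\lambda_1+\lambda_2:\lambda_1,\lambda_2\in\Sigma\setminus\{0\}\}$$
is closed and countable. We put $\mathcal I=(E,E+\gamma)\setminus\tau$.

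### 5.1 Configurations of large diameter

**Proposition 5.1.** *For each window $I\subset\mathcal I$ there is a window $K\subset\mathcal O\cap(0,E)$ such that $(D,I,(K,L))$ is confining for every $L\geq5$.*

*Proof.* Take $I\Subset I'\subset\mathcal I$. If $\lambda_1,\lambda_2\ge\gamma$ and $\lambda_1+\lambda_2\in I'$, then both are less than $E$, and one of them is outside $\Sigma$. By compactness, there is a window $I_1\subset(0,E)\setminus\Sigma$ whose interior always contains one of them. On $\mathcal F^+\otimes\mathcal F^+$ we thus have
$$g_I(H^{(2)})\approx\big[g_{I_1}(H)\otimes1+(1-g_{I_1}(H))\otimes g_{I_1}(H)\big]\int_{|s|\le T}\hat g_I(s)\,U(s)\otimes U(s)\,ds .$$

Let $K_1\subset\mathcal O\cap(0,E)$ clear $I_1$. Take $K_1\Subset K\subset\mathcal O\cap(0,E)$ and $\Phi^\pm=\Phi^\pm_{(K,L)}$. By Proposition 2.7(a) and Definition 2.8, there is $t_0=M_0T$ such that $\Phi^+U(t_0+s)g_{I_1}(H)\Phi^-\approx0$ for $|s|\le T$. With $f=e^{-it_0\lambda}g_I$, it follows that
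$$(\Phi^+\otimes\Phi^+)\,f(H^{(2)})\,(\Phi^-\otimes\Phi^-)\approx0\quad\text{on }\mathcal F^+\otimes\mathcal F^+.\tag{5.1}$$

We transfer (5.1) to $Z=\Phi^+f(H)\Phi^-$. By Lemma 2.3(b) and the finite range of $\Phi^-$, we have $Z\approx Z1(\operatorname{rad}\le\Lambda_0T)$ for some $\Lambda_0$. Let $\Lambda_1$ be large and $\Lambda=2n_0(\Lambda_0+\Lambda_1)$.

A configuration with $\operatorname{rad}\le\Lambda_0T$ and $D>\Lambda T$ splits into two nonempty parts at distance greater than $2\Lambda_1T$. Choosing one splitting for each such configuration defines an isometry $\iota$ from their span into $\mathcal F^+\otimes\mathcal F^+$.

Let $\mathcal U$ be the set of pairs of nonempty configurations with
$$\operatorname{dist}(X,Y)>\Lambda_1T,\qquad \operatorname{rad}(X\cup Y)\le\Lambda_1T/2.$$
Let $\mathcal J$ be the union map on $\mathcal U$, extended by $0$. Each of the $n_0$ covering balls meets at most one of $X$ and $Y$, so $\|\mathcal J\|\le2^{n_0/2}$. We have $\mathcal J\iota=1$. The range of $\iota$ is supported at distance at least $(\Lambda_1/2-\Lambda_0)T$ from the complement of $\mathcal U$.

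Consider pairs at distance more than $CT$ from that complement, where $C$ is large but independent of $\Lambda_1$. On such pairs the components of the two parts are extracted and reinserted independently. So (3.2) and the binomial formula give
$$\Phi^\pm\mathcal J=\mathcal J(\Phi^\pm\otimes\Phi^\pm)p^{(2)}.$$
Here $p^{(2)}$ bounds the total number of components by $n_0$, and it commutes with $\Phi^\pm\otimes\Phi^\pm$. On the same pairs, Lemma 2.3(d) gives $f(H)\mathcal J\approx\mathcal Jf(H^{(2)})$.

By finite range and Lemma 2.3(c), each of the three factors lowers the distance to the complement of $\mathcal U$ by at most $CT$, up to negligible errors. Hence, for $\Lambda_1$ large,
$$Z\mathcal J\iota\approx\mathcal Jp^{(2)}(\Phi^+\otimes\Phi^+)f(H^{(2)})(\Phi^-\otimes\Phi^-)p^{(2)}\iota\approx0 .$$
So $Z1(D>\Lambda T)\approx0$. The same argument applies to $Z^*$. ∎

### 5.2 The new bands

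**Lemma 5.2.** *Let $I$ and $Z$ be as in Proposition 5.1. Uniformly for real $k$ and for $\lambda$ in a compact subset of the interior of $I$, the projection $P=P_\lambda(k)$ satisfies*
$$\|\sigma_k(Z)P-e^{-it_0\lambda}P\|+\|P\sigma_k(Z)-e^{-it_0\lambda}P\|+\|1(D>\Lambda T)P\|=O(e^{-cT}).$$

*Proof.* By the adjoint of Proposition 2.7(d), uniformly for $t\ge2T$,
$$\big\|\sigma_k(1-\Phi^\pm)\,e^{\pm itH(k)}g_I(H(k))\,1(D\le vt/2)\big\|=O(e^{-cT}).$$
Apply this to an eigenvector and let $t\to\infty$. We get $\|\sigma_k(1-\Phi^\pm)P\|=O(e^{-cT})$, which gives the first two bounds. The third follows from the first, since $Z\approx1(D\le\Lambda T)Z$. ∎

**Proposition 5.3.** *The set $\mathcal I\setminus\mathcal O$ has no accumulation point in $\mathcal I$. More precisely, outside a set $\mathcal S$ without accumulation point in $\mathcal I$, the energies of $\mathcal I$ are regular, and the assumption of Lemma 4.4 holds for $H(k)$ and $m=D$ on every window in $\mathcal I\setminus\mathcal S$.*

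*Proof.* Fix $E_0\in\mathcal I$ and a real $k_0$. By Propositions 5.1 and 4.2(b),
$$R(k,z):=e^{-D}(H(k)-z)^{-1}e^{-D}=A(k,z)/d(k,z)$$
near $(k_0,E_0)$.

Apply the Weierstrass preparation theorem and Puiseux's theorem in a small neighbourhood of this point. The only possible zero of $d(k_0,\cdot)$ is $E_0$. On each side of $k_0$, the zeros of $d(k,\cdot)$ form finitely many disjoint branches, given by convergent series in a fractional power of $|k-k_0|$. After shrinking the neighbourhood, each branch is either nowhere real, or identically $E_0$, or real with nonzero derivative.

Consider a real point $(k_1,\lambda_1)$ of this neighbourhood with $\lambda_1\ne E_0$. Near it, either $R$ is holomorphic, or its only singularity is a pole along one real branch $z=\lambda(k)$ with $\lambda'\neq0$. This pole is simple, because $\|R(k,z)\|\le1/\operatorname{Im}z$ for real $k$. So
$$R(k,z)=\frac{\tilde P(k)}{\lambda(k)-z}+\text{a holomorphic function},\tag{5.2}$$
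where $\tilde P$ is holomorphic and equals $e^{-D}P_{\lambda(k)}(k)e^{-D}$ for real $k$.

The blocks $1(D=i)P_{\lambda(k)}(k)1(D=j)$ therefore extend to a complex disc around $k_1$, where they are $O(e^{i+j})$. On the real diameter they are $O(e^{-c(i+j)})$, by Lemma 5.2. By the two constants theorem, they are $O(e^{-c(i+j)/2})$ on a smaller disc. Hence $e^{\varepsilon D}P_{\lambda(k)}(k)e^{\varepsilon D}$ is analytic for small $\varepsilon$. In particular, the rank of the projection is constant, possibly zero. This is the condition of Definition 2.4.

Since $k_0$ ranges over a compact circle, all this holds for every real $k_1$ and every $\lambda_1$ in a punctured neighbourhood of $E_0$. The assumption of Lemma 4.4 follows from (5.2), Stone's formula and compactness. ∎

### 5.3 End of the proof of Theorem 2.9

**Proposition 5.4.** *For each window $I\subset\mathcal I\setminus\mathcal S$ there is a window $K''\subset\mathcal O\cap(0,E+\gamma)$ such that $(\mu,I,(K'',L))$ is confining for every $L\geq5$.*

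*Proof.* Take $I\Subset I'\subset\mathcal I\setminus\mathcal S$, and let $K$ be given by Proposition 5.1 for $I'$. Choose windows
$$K\cup I\Subset K'\Subset K''\subset\mathcal O\cap(0,E+\gamma).$$
Put $\alpha=(K,L+4)$, $\alpha'=(K',L+2)$ and $\alpha''=(K'',L)$. Let $Z$ be the operator of the confining triple $(D,I',\alpha)$.

By Proposition 2.7(a) and Lemma 4.3, for $t_1=M_1T$ with $M_1$ large,
$$Z':=\Phi_{\alpha''}^+U(t_1)g_I(H)\Phi_{\alpha''}^-\approx\Phi_{\alpha''}^+\,Z\,U(t_1-2t_0)g_I(H)\,Z\,\Phi_{\alpha''}^- .\tag{5.3}$$
In particular, $Z'1(D>\Lambda'T)\approx0$ for $\Lambda'$ large.

We next take symbols in (5.3). By Lemma 4.4, the continuous spectrum of $H(k)$ contributes $O(e^{-cT})$ if $M_1$ is large. The point part of $g_I(H(k))$ is $\Pi_I^+(k)+\Pi_I^-(k)+O(e^{-cT})$. So Lemma 5.2 gives
$$\sigma_k(Z')=\sigma_k(\Phi_{\alpha''}^+)\,e^{-it_1H(k)}\big(\Pi_I^+(k)+\Pi_I^-(k)\big)\,\sigma_k(\Phi_{\alpha''}^-)+O(e^{-cT}).$$

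The component of $A_{\alpha'}^\pm\Phi_{\alpha''}^\pm\approx0$ whose second factor is $\Omega$ reads $B_{\alpha'}^\pm\Phi_{\alpha''}^\pm\approx0$. Since $I\Subset K'$, we also have $\Pi_I^\pm(k)\sigma_k(B_{\alpha'}^\pm)=\Pi_I^\pm(k)+O(e^{-cT})$. Hence $\Pi_I^\pm(k)\sigma_k(\Phi_{\alpha''}^\pm)$ and its adjoint are $O(e^{-cT})$. It follows that
$$\sup_k\|\sigma_k(Z')\|=O(e^{-cT}).$$

On $\{\ell>\Lambda'T\}$ with $\Lambda'$ large, $Z'$ agrees with the convolution of symbol $\sigma_k(Z')$ up to a negligible error. For the two outer factors this follows from their finite range. For the middle factor it follows from Lemma 2.3(c) and (d), with $\mathcal J=1(\ell\ge0)$.

Therefore $Z'1(\mu>\Lambda'T)\approx0$. The same argument applies to the adjoint. ∎

By Propositions 5.4 and 4.2(a), $e^{-\mu}(H-z)^{-1}e^{-\mu}$ extends meromorphically across $\mathcal I\setminus\mathcal S$. Its real poles are simple, and they are exactly the eigenvalues of $H$ in that set. These eigenvalues thus have no accumulation point in $\mathcal I\setminus\mathcal S$.

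Let $\Sigma'$ be the union of $\Sigma$, $\{E+\gamma\}$, $\tau\cap[E,E+\gamma]$, $\mathcal S$ and these eigenvalues. It is closed and countable, and $(0,E+\gamma)\setminus\Sigma'\subset\mathcal O$.

Take windows $I\Subset I'\subset(E,E+\gamma)\setminus\Sigma'$. Let $K''$ be given by Proposition 5.4 for $I'$, and choose $K''\Subset K'''\subset\mathcal O\cap(0,E+\gamma)$. Given $L$, apply Lemma 4.3 to the confining triple $(\mu,I',(K'',L+2))$ and the class $(K''',L)$. For $V,V'$ as in Definition 2.8, we obtain
$$V'^*U(t)g_I(H)V\approx V'^*Z'\,FU(t-2t_1)g_I(H)F\,Z'V,\qquad F=1(\mu\le\Lambda'T).$$
There is no pole on $I'$, so Lemma 4.4 applies. The right side is therefore negligible for $MT\le t=O(T)$, with $M$ large. Thus $K'''$ clears $I$.

Finally, a general window in $(0,E+\gamma)\setminus\Sigma'$ is the disjoint union of a window below $E$ and a window above $E$. It is cleared by any window of $\mathcal O\cap(0,E+\gamma)$ whose interior contains the two clearing windows, because $A_{\alpha'}^\pm V\approx0$ implies $A_\alpha^\pm V\approx0$ for $\alpha\prec\alpha'$. This proves Theorem 2.9 for $E+\gamma$. ∎

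## Appendix. Proof of Lemma 2.3

We use the method of Combes and Thomas [6]. Call a real function $\varphi(X)$ *slow* if it changes by at most $\varepsilon_1$ whenever one $h_x$ changes $X$. With $\varepsilon_0=\varepsilon_1/2r$, the $\varepsilon_0$-Lipschitz functions are slow.

Each $h_x$ is a sum of boundedly many blocks between prescribed nonempty traces of $X$ on its ball. Conjugation by $e^\varphi$ multiplies each block by a function equal to $1+O(\varepsilon_1)$. Hence, for bounded slow $\varphi$,
$$|\langle u,(e^\varphi He^{-\varphi}-H)u'\rangle|\le C\varepsilon_1\|N^{1/2}u\|\,\|N^{1/2}u'\| .$$
For small $\varepsilon_1$, a Neumann series gives
$$\big\|\langle N\rangle^{1/2}e^\varphi(H-z)^{-1}e^{-\varphi}\langle N\rangle^{1/2}\big\|\le C,\qquad z\in\mathcal C.\tag{A.1}$$
With a smaller $\varepsilon_1$, the same bound holds on any compact subset of the resolvent set. Unbounded $\varphi$ are handled by truncation, and the argument applies equally to $H^{(2)}$.

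Part (c) follows from (A.1) and Cauchy's formula.

For (d), write
$$(H_2-z)^{-1}\mathcal J-\mathcal J(H_1-z)^{-1}=-(H_2-z)^{-1}(H_2\mathcal J-\mathcal JH_1)\,1(\varphi\le0)\,(H_1-z)^{-1}.$$
The factor $H_2\mathcal J-\mathcal JH_1$ is form bounded by $C\|\mathcal J\|N$. It remains to apply (A.1) with the weight $-\varepsilon_0\varphi$ and to integrate over $\mathcal C$.

For (a), note that $H$ changes $N$ by a bounded amount, so it maps $\operatorname{Dom}N^{s+1}$ to $\operatorname{Dom}N^s$. Conversely, $(s+\frac12)\log(N+n)$ is slow for large $n$. So (A.1) at $z=-1$ shows that $(H+1)^{-1}$ maps $\operatorname{Dom}N^s$ to $\operatorname{Dom}N^{s+1}$. The assertion for $H(k)$ follows by truncating the powers of $N$ and applying $\sigma_k$.

For (b) we follow the argument of [13]. Choose $n_0$ with $\gamma n_0/2\ge E+2$, and set
$$\hat H=H+\gamma n_01(N\le n_0),\qquad\varphi=\varepsilon_0\operatorname{rad}.$$
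The real part of $e^\varphi\hat He^{-\varphi}$ is at least $\gamma n_0/2$. So $\|e^\varphi(\hat H-z)^{-1}e^{-\varphi}\|\le1$ for $\operatorname{Re}z\le E+1$.

Take $f\in C_0^\infty((-1,E+1))$ equal to 1 on $[0,E]$, so that $f(\hat H)=0$. The Helffer–Sjöstrand formula writes $f(H)=f(H)-f(\hat H)$ as an absolutely convergent integral of multiples of
$$(\hat H-z)^{-1}1(N\le n_0)(H-z)^{-1},\qquad \operatorname{Re}z\le E+1 .$$
Since $\varphi=0$ when $N\le n_0$, the operator $e^\varphi f(H)$ is bounded. ∎

## References

[1] C. Allard, R. Froese, *A Mourre estimate for a Schrödinger operator on a binary tree*, Rev. Math. Phys. 12 (2000).

[2] D. Babbitt, L. Thomas, *Ground state representation of the infinite one-dimensional Heisenberg ferromagnet*, II, Comm. Math. Phys. 54 (1977); III, J. Math. Phys. 19 (1978).

[3] S. Bachmann, W. Dybalski, P. Naaijkens, *Lieb–Robinson bounds, Arveson spectrum and Haag–Ruelle scattering theory for gapped quantum spin systems*, Ann. Henri Poincaré 17 (2016).

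[4] J.-M. Bouclet, *Strichartz estimates on asymptotically hyperbolic manifolds*, Anal. PDE 4 (2011).

[5] M. Breeling, A. Soffer, *Three-body dispersive scattering*, arXiv:1901.09438.

[6] J.-M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).

[7] J. Dereziński, C. Gérard, *Asymptotic completeness in quantum field theory. Massive Pauli–Fierz Hamiltonians*, Rev. Math. Phys. 11 (1999).

[8] M. Engelmann, J. S. Møller, M. G. Rasmussen, *Local spectral deformation*, arXiv:1508.03474.

[9] V. Enss, *Asymptotic completeness for quantum mechanical potential scattering I*, Comm. Math. Phys. 61 (1978).

[10] C. Gérard, *The Mourre estimate for regular dispersive systems*, Ann. Inst. H. Poincaré Phys. Théor. 54 (1991).

[11] G. M. Graf, *Asymptotic completeness for N-body short-range quantum systems: a new proof*, Comm. Math. Phys. 132 (1990).

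[12] G. M. Graf, D. Schenker, *2-magnon scattering in the Heisenberg model*, Ann. Inst. H. Poincaré Phys. Théor. 67 (1997).

[13] M. Griesemer, *Exponential decay and ionization thresholds in non-relativistic quantum electrodynamics*, J. Funct. Anal. 210 (2004).

[14] O. Häggström, *Infinite clusters in dependent automorphism invariant percolation on trees*, Ann. Probab. 25 (1997).

[15] K. Hepp, *Scattering theory in the Heisenberg ferromagnet*, Phys. Rev. B 5 (1972).

[16] R. J. Iorio, M. O'Carroll, *Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials*, Comm. Math. Phys. 27 (1972).

[17] P. D. Lax, R. S. Phillips, *Scattering Theory*, Academic Press (1967).

[18] D. Ruelle, *A remark on bound states in potential-scattering theory*, Nuovo Cimento A 61 (1969).

[19] I. M. Sigal, A. Soffer, *The N-particle scattering problem: asymptotic completeness for short-range systems*, Ann. of Math. 126 (1987).

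[20] D. A. Yarotsky, *Quasi-particles in weak perturbations of non-interacting quantum lattice systems*, arXiv:math-ph/0411042.
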